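\documentclass[oneside,abstracton]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ko}{\mathcal K_o^n}
\newcommand{\Kp}{\mathcal K_+^n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Vtr}{\mathcal V^{\mathrm{tr}}}
\newcommand{\GL}[1][n]{\operatorname{GL}(#1)}
\newcommand{\SL}[1][n]{\operatorname{SL}(#1)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}

\title{Multiplicity One for Centro-Affine Valuations}
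\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that for $n\geq3$ every irreducible representation of $\GL$, of finite or infinite
dimension, admits up to scalars at most one continuous covariant valuation on convex bodies
containing the origin in their interiors. For $\SL$-covariance and $n\geq5$, the space of such
valuations has dimension at most eight. For representations with at least two non-integral
exponents the valuations are classified: they are moments of partial polar bodies.
We also show that every continuous $\GL$-invariant bivaluation satisfies the
Holmes--Thompson duality.
\end{abstract}

\section{Introduction}

A function $\mu$ on a family of sets, with values in a vector space, is a valuation if
\[
	\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)
\]
as soon as all four sets belong to the family.

Ever since Hadwiger's characterization of the intrinsic volumes, a main goal of the subject has
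been to single out geometric constructions by this property and their symmetries. In the
centro-affine theory, the family is the space $\Ko$ of convex bodies in $\R^n$ with the origin as an
interior point, and the symmetries are linear maps. The upper semicontinuous $\SL$-invariant
valuations on $\Ko$ were found by Ludwig and Reitzner \cite{LR} and Haberl and Parapatits
\cite{HP14}. The latter authors then turned to tensors. Write $h_K$ for the support function of
$K$, $K^*$ for its polar body, $u_x$ for the outer unit normal at $x$, and
\begin{equation}\label{eq:Mrs}
	M^{r,s}(K)=\int_{\partial K}x^{\odot r}\odot u_x^{\odot s}\,h_K^{1-s}(u_x)\,d\mathcal H^{n-1}(x).
\end{equation}

\begin{theorem}[\cite{HP17}]\label{th:HP}
	For $n\geq3$ and $p\geq2$, the measurable $\SL$-covariant valuations on the polytopes in $\Ko$
	with values in $\mathrm{Sym}^p(\R^n)$ are the linear combinations of $M^{p,0}(P)$ and $M^{0,p}(P^*)$.
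\end{theorem}

There are many results of this kind, on various classes of convex sets. They concern valuations
whose values are matrices \cite{Lud03}, tensors \cite{ZC,ZY}, convex bodies
\cite{Lud10,Hab,HW}, measures \cite{HP14b}, or functions \cite{Li}. Each type of target has needed
its own proof. Once degree and parity are fixed, however, typically a single operator remains.

The aim of this article is to prove such a uniqueness statement for all irreducible targets at
once. By a \emph{representation} $W$ of $\GL=\operatorname{GL}(n,\R)$ we mean the continuous dual, with
the weak topology, of a smooth admissible Fr\'echet representation of finite length and moderate
growth. Every admissible Banach representation of finite length embeds continuously in such a $W$ of
the same length, its space of distribution vectors (see \cite[Chapter 11]{Wal}). So our results
apply to tensors of any type, to irreducible unitary representations, and to homogeneous functions,
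measures and distributions on spheres, Grassmannians and flag manifolds. A map
$\mu\colon\Ko\to W$ is called covariant under a group of linear maps if $\mu(gK)=g\mu(K)$ for all
$g$ in the group. Our main result is the following.

\begin{theorem}\label{th:main}
	Let $n\geq3$ and let $W$ be an irreducible representation of $\GL$. Then any two continuous
	$\GL$-covariant valuations $\Ko\to W$ are linearly dependent.
\end{theorem}

For a reducible $W$, the number of independent valuations is consequently at most the length of $W$.
For translation invariant valuations, the corresponding uniqueness is a consequence of Alesker's
irreducibility theorem \cite{Ale}, and there only finitely many representations occur. Continuity
cannot be weakened to upper semicontinuity, since the constants and centro-affine surface area are
both $\GL$-invariant. Note also that our regularity assumption is stronger than the one of
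Theorem~\ref{th:HP}.

An essential feature of Theorem~\ref{th:HP} is that no homogeneity is assumed. This too has a
counterpart for all targets.

\begin{theorem}\label{th:SL}
	Let $n\geq3$ and let $W$ be an irreducible representation of $\GL$. The dimension of the space of
	continuous $\SL$-covariant valuations $\Ko\to W$ is bounded in terms of $n$ alone. If $n\geq5$,
	then this space is spanned by valuations with
	\begin{equation}\label{eq:weight}
		\mu(gK)=|\det g|^{s}(\sgn\det g)^{\varepsilon}\,g\mu(K),\qquad g\in\GL,
	\end{equation}
	at most four values of $s\in\C$ occur, and the dimension is at most eight.
\end{theorem}

No such bound exists in the plane, where $\mathrm{Sym}^p(\R^2)$ admits $p+1$ independent valuations
\cite{HP17}.

Let us now describe the valuations themselves. Denote by $\Kp$ the set of bodies in $\Ko$ whose
boundary is smooth and positively curved. For $K\in\Kp$ and $0\leq k\leq n$, let
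$v=\frac12h_{K^*}^2$ and define the \emph{partial polar body}
\[
	K^{[k]}=\bigl\{(\partial_1v(x),\ldots,\partial_kv(x),x_{k+1},\ldots,x_n):x\in K\bigr\}.
\]
These star bodies lead from $K^{[0]}=K$ to $K^{[n]}=K^*$. A character
$t\mapsto|t|^p(\sgn t)^\varepsilon$ of $\R^\times$ is said to have exponent $p\in\C$. For
$1\leq k\leq n-1$ and characters $\sigma,\sigma'$ with exponents $p,q$ of positive real part, set
\begin{equation}\label{eq:Mk}
	M_k^{\sigma,\sigma'}(K)(g)=\int_{(g^{-1}K)^{[k]}}\sigma(w_1)\,\sigma'(w_n)\,dw,\qquad g\in\GL .
\end{equation}
In Subsection~\ref{sec:principal} this definition is extended, as a generalized function of $g$, to
all $K\in\Ko$ and all $p,q\notin\Z$. For $k=1$ and monomials $w_1^pw_n^q$, the divergence theorem
turns \eqref{eq:Mk} into integrals of the type \eqref{eq:Mrs} with $r=q$ and $s=p+2$.

Let $B$ be the group of invertible upper triangular matrices, and let
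$\theta(b)=\prod_a\theta_a(b_{aa})$ be a character of $B$ with exponents $s_1,\ldots,s_n$. The
principal series $I(\theta)$ consists of the generalized functions $F$ on $\GL$ with
$F(gb)=\theta(b)F(g)$, and $\GL$ acts on it by left translations. By Casselman's subrepresentation
theorem, every irreducible $W$ is contained in some $I(\theta)$. Two neighboring exponents with
non-integral difference can be interchanged, up to shifts by $\pm1$, without changing the
isomorphism class of $I(\theta)$. This is the well-known statement for $\GL[2]$ combined with
induction in stages. Thus, if at least two exponents are non-integral, we may assume that $s_1$ and
$s_n$ are.

\begin{theorem}\label{th:class}
	Let $n\geq3$ and $s_1,s_n\notin\Z$. A non-zero continuous $\GL$-covariant valuation
	$\mu\colon\Ko\to I(\theta)$ exists if and only if
	\begin{equation}\label{eq:theta}
		\theta(b)=\frac{\sigma(b_{11})\,|b_{11}\cdots b_{kk}|}{\sigma'(b_{nn})\,|b_{k+1,k+1}\cdots b_{nn}|}
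	\end{equation}
	for some $k\in\{1,\ldots,n-1\}$ and characters $\sigma,\sigma'$. In this case, $\mu$ is a
	multiple of $M_k^{\sigma,\sigma'}$.
\end{theorem}

In particular, three non-integral exponents rule out any valuation. For representations with at most
one non-integral exponent, Theorem~\ref{th:main} still gives uniqueness, but we do not list those
for which a valuation exists.

Our last result involves no representations. A bivaluation is a function of two bodies which is a
valuation in each of them. The Holmes--Thompson area of $\partial K$ in the normed space with unit
ball $L$ is an example, and Ludwig \cite{Lud10} characterized it by this property among Minkowski
areas. Holmes and Thompson \cite{HT} discovered that it does not change when $(K,L)$ is replaced by
$(L^*,K^*)$. This turns out to be a general law.

\begin{theorem}\label{th:dual}
	Let $n\geq3$ and let $b\colon\Ko\times\Ko\to\C$ be a continuous bivaluation with
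	$b(gK,gL)=b(K,L)$ for all $g\in\GL$. Then
	\[
		b(K,L)=b(L^*,K^*)
	\]
	for all $K,L\in\Ko$.
\end{theorem}

The proofs have two parts. First, we attach to every continuous valuation its first variation, a
closed current on $\GL/\GL[n-1]$ with $n$ components. The multiplicity one theorem of Aizenbud and
Gourevitch \cite{AG} and Sun and Zhu \cite{SZ} applies to each component and would give the bound
$n$ in Theorem~\ref{th:main}. Second, we show that closedness ties the components together.

For smooth valuations, the description by closed forms is due to Bernig and Br\"ocker \cite{BB} and
its variational meaning to Bernig and Fu \cite{BF}; see also \cite{BGG}. Distributions and currents
were attached to translation invariant continuous valuations in \cite{GW,AFa}. That smoothness under
a group forces differentiability under Minkowski operations was observed, for affine smooth
valuations on polytopes, by Knoerr \cite{Kno}; Lemma~\ref{le:Lambda} is a result of this type. The
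shape of Theorem~\ref{th:class} parallels Prasad's description \cite{Pra} of representations of the
$p$-adic $\GL[3]$ with a $\GL[2]$-invariant form.

\section{Notation and preliminary results}

Throughout, $n\geq3$, $m=n-1$ and $G=\GL$. The subgroup $H=\GL[m]$ is embedded in the upper left
corner, $B^n$ is the Euclidean unit ball, and $C$ stands for various constants. Standard facts on
convex bodies can be found in \cite{Sch}, and those on finite-dimensional representations in
\cite{GoWa}.

Functions on $S^{n-1}$ are identified with their positively $1$-homogeneous extensions, on which $G$
acts by $(gf)(u)=f(g^tu)$. Bodies are identified with their support functions. Then $\Kp$ is an open
convex subset of $C^\infty(S^{n-1})$, and it is dense in $\Ko$. The union $K\cup L$ is convex if and
only if $\min\{h_K,h_L\}$ is convex. In this case, adding a convex body commutes with union and
intersection, and polarity interchanges the two.

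Let $\cV$ be the Fr\'echet space of continuous valuations $\varphi\colon\Ko\to\C$ with the topology
of locally uniform convergence and the action $(g\varphi)(K)=\varphi(g^{-1}K)$. If $W$ is the dual of
$\pi$, then by the uniform boundedness principle the continuous $G$-covariant valuations $\Ko\to W$
correspond to the elements of $\Hom_G(\pi,\cV)$, the space of continuous intertwining maps. The same
holds for $\SL$.

We need two facts about polytopes. The first is a known relation in the algebra of convex chains
(cf.\ \cite{PK}).

\begin{lemma}\label{le:relation}
	Let $P$ be the convex hull of $v_1,\ldots,v_d$ and $\varphi\in\cV$. Then
	\[
		\sum_{S\subseteq\{1,\ldots,d\}}(-1)^{|S|}\varphi\Bigl(K+(d-|S|)\delta P+\delta\sum_{i\in S}v_i\Bigr)=0
	\]
	for all sufficiently small $\delta>0$, locally uniformly in $K\in\Ko$.
\end{lemma}
\begin{proof}
	Set $Q_S=(d-|S|)P+\sum_{i\in S}v_i$. For each $u$ there is an $i$ with $h_P(u)=v_i\cdot u$, and
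	then $h_{Q_S}(u)$ does not depend on whether $i\in S$. So for fixed $x$, the alternating sum of the
	indicator functions of the cones $\{u:h_{Q_S}(u)<x\cdot u\}$ vanishes. These cones are open,
	convex and polyhedral, and they are empty precisely if $x\in Q_S$. Applying the Euler
	characteristic gives $\sum_S(-1)^{|S|}1_{Q_S}=0$.

	By Volland's theorem, a valuation on all polytopes respects linear relations between indicator
	functions (see \cite[Section 6.2]{Sch}). Apply this to $Q\mapsto\varphi(K+(Q\cap Q_0))$, where $Q_0$
	is a small cube centered at the origin and $\varphi(\emptyset)=0$.
\end{proof}

From now on $d=2n-1$. Let $\cQ$ be the compact set of tuples $v\in(B^n)^d$ whose convex hull $P_v$
contains the origin. For a real function $f$ on $S^{n-1}$, let $\|f\|_*$ be the infimum of the total
variations of the signed measures $\kappa$ on $\cQ$ with
\begin{equation}\label{eq:repf}
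	f=\int_{\cQ}h_{P_v}\,d\kappa(v).
\end{equation}
Since $h_P\circ g=h_{g^tP}$, we have
\begin{equation}\label{eq:normg}
	\|f\circ g\|_*\leq\|g\|\,\|f\|_*,\qquad g\in G .
\end{equation}

\begin{lemma}\label{le:norm}
	With $N=n+2$, every $f\in C^\infty(S^{n-1})$ satisfies $\|f\|_*\leq C\|f\|_{C^N}$.
\end{lemma}
\begin{proof}
	By a partition of unity and rotations, we can assume that $f$ is supported in a fixed cap inside
	$\{u_n>0\}$. Write $u=(u',u_n)$ and regard such functions as functions of $y\in\R^m$ by evaluating
	at $(y,1)$. The function $\max\{u_n,\|u'\|_\infty\}-\|u'\|_\infty$ is a difference of two of the
	$h_{P_v}$. It vanishes for $u_n\leq0$ and corresponds to the tent $(1-\|y\|_\infty)_+$. Let
	$t_j(y)=c\,2^{jm}(1-2^j\|y\|_\infty)_+$ have integral one. By \eqref{eq:normg},
	$\|t_j*f'\|_*\leq C2^{jn}\|f'\|_\infty$ for continuous $f'$ supported in a fixed bounded set.

	Put $f_0=f$ and $f_{j+1}=f_j-t_j*f_j$. The supports of the $f_j$ stay bounded. The commuting
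	operators $f'\mapsto f'-t_j*f'$ have norm at most $2$ on $C^r$, and at most $C2^{-j}$ from $C^{r+1}$
	to $C^r$. Using the second bound for the last $N$ steps gives
	$\|f_j\|_\infty\leq C2^{j-jN}\|f\|_{C^N}$. Hence $f=\sum_jt_j*f_j$, and the corresponding series
	of measures converges with the required bound.
\end{proof}

Next, we describe the manifold on which first variations live. Let
\[
	X=\{(x,\xi)\in\R^n\times\R^n:x\cdot\xi=1\},\qquad g(x,\xi)=(gx,g^{-t}\xi).
\]
Already $\SL$ acts transitively, and the stabilizer of $o=(e_n,e_n)$ in $G$ is $H$. For
$i\leq j$, let $O_{ij}$ be the set of points such that $\xi_i$ is the first non-zero coordinate of
$\xi$ and $x_j$ is the last non-zero coordinate of $x$. By Gaussian elimination, these sets are the
$B$-orbits in $X$. The orbit $O_{ij}$ contains $(e_j,e_i+e_j)$ if $i<j$, and $(e_j,e_j)$ if $i=j$.

The contact form $\alpha=\xi\cdot dx$ and its Reeb field $(x,-\xi)$ are invariant. We identify forms
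on $\ker\alpha$ with forms on $X$ that are annihilated by the Reeb field, and call them horizontal. A
horizontal $r$-form $\psi$ with $r\leq m$ is primitive if $(d\alpha)^{m-r+1}\wedge\psi=0$. Three facts
from symplectic linear algebra will be used. Every horizontal $m$-form is a primitive form plus a
multiple of $d\alpha$. Every horizontal $(m+1)$-form is a multiple of $d\alpha$. A primitive form which
vanishes on a non-empty open set of Lagrangian subspaces of $\ker\alpha$ is zero.

The normal cycle of $K\in\Ko$ is $N(K)=X\cap(K\times K^*)$, oriented like $\partial K$. For every
smooth $m$-form $\omega$ on $X$, the map $K\mapsto\int_{N(K)}\omega$ belongs to $\cV$ (see
\cite{AFu}). We also use the coordinates $(x,u)$ with $u=\xi/|\xi|$, in which
$X=\{x\cdot u>0\}\subset\R^n\times S^{n-1}$. For $h\in\Kp$, the normal cycle is then the Legendrian
submanifold $\{(\nabla h(u),u)\}$. Its tangent space is the graph of $Q=\nabla^2h(u)$, a positive
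definite form on $u^\perp$. Every such triple $(x,u,Q)$ is realized by the ellipsoid with support
function
\begin{equation}\label{eq:ellipsoid}
	u'\mapsto\bigl((x\cdot u')^2+(x\cdot u)\,Qu'\cdot u'\bigr)^{1/2},\qquad\text{where }Qu=0 .
\end{equation}

We let $G$ act on forms by $g\psi=\sgn(\det g)\,(g^{-1})^*\psi$. The bundle $\cE$ of primitive
$m$-forms splits as $\cE_0\oplus\cdots\oplus\cE_m$, where $\cE_j$ has degree $j$ in $d\xi$ and degree
$m-j$ in $dx$. The fiber $\tau_j$ of $\cE_j$ at $o$ is an irreducible $H$-module. It has highest
weight vector $d\xi_1\wedge\cdots\wedge d\xi_j\wedge dx_{j+1}\wedge\cdots\wedge dx_m$ and highest weight
\[
	\lambda^j=(\underbrace{1,\ldots,1}_{j},\underbrace{-1,\ldots,-1}_{m-j}).
\]
Sections of $\cE_j$ are the same as functions $F\colon G\to\tau_j$ with $F(gh)=h^{-1}F(g)$ for $h\in H$.

The Lie algebra of $G$ is
$\mathfrak g=\mathfrak p'\oplus\mathfrak p''\oplus\R\Id\oplus\mathfrak h$, where the abelian subalgebras
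$\mathfrak p'$ and $\mathfrak p''$ are spanned by the matrix units $E_{an}$ and $E_{na}$, $a\leq m$,
respectively. At $o$, the first moves only $x$ and the second only $\xi$. As
$[\mathfrak p',\mathfrak p'']\subseteq\R\Id\oplus\mathfrak h$, the horizontal part of the exterior
derivative is $d'+d''$, where $d'$ and $d''$ are the alternations of the left invariant derivatives
along $\mathfrak p'$ and $\mathfrak p''$. They raise the degree in $dx$ and $d\xi$, respectively.

Denote by $\cZ$ the space of generalized sections $\psi=\sum_j\psi_j$ of $\cE$ with
$d(\alpha\wedge\psi)=0$, with the weak topology. Since $d\alpha\wedge\psi=0$, this condition reads
\begin{equation}\label{eq:chain}
	d''\psi_j+d'\psi_{j+1}=0,\qquad j=0,\ldots,m-1 .
\end{equation}
The spaces of generalized sections of $\cE_j$ which are annihilated by $d''$ and by $d'$ are denoted
by $\cA_j$ and $\cB_j$, respectively. For $\cA_m$ and $\cB_0$ the condition is void.

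Finally, we quote two theorems from representation theory.

\begin{theorem}[{\cite[Theorems A and B]{AG}, \cite{SZ}}]\label{th:AG}
	Every distribution on $G$ which is invariant under conjugation by $H$ is invariant under
	transposition. If $\pi$ and $\tau$ are irreducible smooth admissible Fr\'echet representations of
	moderate growth of $G$ and $H$, respectively, then $\dim\Hom_H(\pi,\tau)\leq1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem B]{KO}}]\label{th:KO}
	Let $G_1$ be a connected semisimple Lie group with finite center and $H_1$ a closed connected
	subgroup. Suppose that a Borel subgroup has an open orbit on the complexification of $G_1/H_1$.
	Then there is a constant $C$ such that, for every homogeneous vector bundle of rank $r$ over
	$G_1/H_1$, each irreducible admissible representation has at most $Cr$ linearly independent
	intertwining maps into its smooth sections.
\end{theorem}

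Both theorems can be applied to maps into generalized sections. Indeed, by \cite{DM} every vector of
$\pi$ is a finite sum of convolutions with test functions on the group, which acts transitively on
$X$. So a continuous intertwining map from $\pi$ to generalized sections of $\cE_j$ has smooth values,
and it is continuous into $C^\infty$ by the closed graph theorem. It is determined by its composition
with the evaluation at $o$, which for the group $G$ lies in $\Hom_H(\pi,\tau_j)$.

\section{Proof of the Main Results}

\subsection{The first variation}

\subsubsection{Derivatives along Minkowski sums}

Let $\Vtr$ be the Fr\'echet space of those $\varphi\in\cV$ for which all derivatives
$\partial^\beta\varphi(K)=\partial_y^\beta\varphi(K+y)|_{y=0}$ exist and are continuous in $K$. Let
$\cV^\infty$ be the space of $G$-smooth vectors in $\Vtr$. For $\varphi\in\cV$ set
\begin{equation}\label{eq:mollify}
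	S_\epsilon\varphi(K)=\int_G\int_{\R^n}\rho_\epsilon(g)\rho'_\epsilon(y)\,
	\varphi(g^{-1}K+y+\epsilon B^n)\,dy\,dg ,
\end{equation}
where $\rho_\epsilon,\rho'_\epsilon$ are smooth compactly supported approximate identities and
$|y|<\epsilon$ on the support of $\rho'_\epsilon$. Then $S_\epsilon\varphi\in\cV^\infty$ and
$S_\epsilon\varphi\to\varphi$ as $\epsilon\to0$. So $\cV^\infty$ is dense in $\cV$.

We begin by showing that derivatives along translations control derivatives in all directions.

\begin{lemma}\label{le:Lambda}
	There are commuting operators $\Lambda_f$ on $\Vtr$, depending linearly on
	$f\in C^\infty(S^{n-1})$, such that
	\begin{equation}\label{eq:derivative}
		\Lambda_f\varphi(h)=\frac d{dt}\Big|_{t=0}\varphi(h+tf),\qquad h\in\Kp .
	\end{equation}
	The map $(f,\varphi)\mapsto\Lambda_f\varphi$ is continuous and $G$-equivariant, and
	\begin{equation}\label{eq:bound}
		|\Lambda_{f_1}\Lambda_{f_2}\varphi(K)|\leq C(\varphi,K)\,\|f_1\|_*\|f_2\|_* .
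	\end{equation}
	Moreover, for $K\in\Ko$ there are a ball $U$ about the origin and a compact set
	$\mathcal C\subset\Ko$ such that for all $\varphi\in\Vtr$ and $\gamma\in C_c^\infty(U)$,
	\begin{equation}\label{eq:weak}
		\Bigl|\int\gamma(y)\Lambda_f\varphi(K+y)\,dy\Bigr|
		\leq C\|f\|_{C^N}\|\gamma\|_{C^d}\sup_{\mathcal C}|\varphi| .
	\end{equation}
\end{lemma}
\begin{proof}
	Let $v\in\cQ$ and $F(t,y)=\varphi(K+tP_v+y)$. Apply Lemma~\ref{le:relation} to the bodies
	$K+tP_v+y$, divide by $\delta^d$ and let $\delta\to0$. This gives
	$\prod_{i=1}^d(\partial_t-\partial_{v_i})F=0$ in the sense of distributions, for $t>0$ and small $y$.
	Let $D_j$ be the $j$-th elementary symmetric polynomial in
	$\partial_{v_1},\ldots,\partial_{v_d}$, and $F_j(t)=D_j\varphi(K+tP_v)$. As all $y$-derivatives of $F$
	are continuous, we may set $y=0$ and obtain $\sum_{j=0}^d(-1)^j\partial_t^{d-j}F_j=0$. If
	$\mathcal I$ denotes integration from $0$, then
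	\[
		R=\sum_{j=0}^d(-1)^j\mathcal I^jF_j
	\]
	is therefore a polynomial of degree less than $d$ on $[0,\infty)$. So $F_0$ is continuously
	differentiable there and $F_0'(0)=R'(0)+F_1(0)$. The number $R'(0)$ is a fixed linear combination of
	values of $R$ on $[0,1]$. Hence there are signed measures $\nu_j$, depending only on $d$, with
	\begin{equation}\label{eq:formula}
		\Lambda_v\varphi(K):=\frac d{dt}\Big|_{t=0^+}\varphi(K+tP_v)
		=\sum_{j=0}^d\int_{[0,1]}D_j\varphi(K+tP_v)\,d\nu_j(t).
	\end{equation}
	This formula shows that the $\Lambda_v$ form an equicontinuous family of commuting operators on
	$\Vtr$, and that $\Lambda_v\varphi$ is continuous in $v$.

	For a signed measure $\kappa$ on $\cQ$ put $\Lambda_\kappa=\int\Lambda_v\,d\kappa$. If $\kappa\geq0$ and
	$L$ is the body with support function \eqref{eq:repf}, then
	\[
		\varphi(K+tL)=\varphi(K)+\int_0^t\Lambda_\kappa\varphi(K+sL)\,ds .
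	\]
	For finitely supported $\kappa$ this is the chain rule, and the general case follows by weak
	approximation. Now let a smooth $f$ be represented by $\kappa=\kappa_+-\kappa_-$, with associated bodies
	$L_\pm$. If $K_t\in\Kp$ has support function $h+tf$ and $t\geq0$, then $K_t+tL_-=K_0+tL_+$. Thus,
	$\varphi(K_t)-\varphi(K_0)=t\Lambda_\kappa\varphi(K_0)+o(t)$. The same applies to $-f$, so
	\eqref{eq:derivative} holds for $\Lambda_f=\Lambda_\kappa$.

	Since $\Kp$ is dense, \eqref{eq:derivative} shows that $\Lambda_f$ is independent of $\kappa$ and
	equivariant. Equicontinuity gives \eqref{eq:bound} and, with Lemma~\ref{le:norm}, the continuity in
	$(f,\varphi)$. Integrating \eqref{eq:formula} by parts in $y$ yields \eqref{eq:weak}.
\end{proof}

By equivariance, $\Lambda$ restricts to a continuous map
$C^\infty(S^{n-1})\times\cV^\infty\to\cV^\infty$. For $\varphi\in\cV^\infty$ and $h\in\Kp$, let
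$E_\varphi[h]$ be the distribution $f\mapsto\Lambda_f\varphi(h)$ on the sphere. Its order is at most $N$.

\begin{lemma}\label{le:minors}
	Let $\varphi\in\cV^\infty$. There is a smooth function $e(x,u,Q)$, which for fixed $(x,u)\in X$ is a
	linear combination of $1$ and the minors of $Q$, such that
	\[
		E_\varphi[h](u)=e(\nabla h(u),u,\nabla^2h(u)),\qquad h\in\Kp .
	\]
\end{lemma}
\begin{proof}
	First, we prove smoothness. Let $A$ be an infinitesimal rotation. By the chain rule,
	$A\varphi'(h)=-\Lambda_{Ah}\varphi'(h)$ for all $\varphi'\in\cV^\infty$. Take
	$\varphi'=\Lambda_f\varphi$ and use $A\Lambda_f\varphi=\Lambda_{Af}\varphi+\Lambda_fA\varphi$. This gives
	\[
		AE_\varphi[h]=E_{\varphi_1}[h],\qquad\varphi_1=A\varphi+\Lambda_{Ah}\varphi\in\cV^\infty .
	\]
	By iteration, all derivatives of $E_\varphi[h]$ are distributions of order at most $N$, with bounds
	that are uniform for $h$ in compact sets. So $E_\varphi[h]$ is smooth and
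	$E_\varphi\colon\Kp\to C^\infty(S^{n-1})$ is continuous. Its derivative in a direction $f$ is
	$E_{\Lambda_f\varphi}$, which is a map of the same kind. Hence $E_\varphi$ is smooth.

	Second, we bound the order of the linearization $\mathcal L_hf=E_{\Lambda_f\varphi}[h]$. If
	$f_1,f_2\geq0$ have disjoint supports, then the valuation property gives
	\[
		\varphi(h+sf_1+tf_2)+\varphi(h)=\varphi(h+sf_1)+\varphi(h+tf_2)
	\]
	for small $s,t\geq0$. Thus $\Lambda_{f_1}\Lambda_{f_2}\varphi(h)=0$, and by linearity the sign
	condition can be dropped. So $\mathcal L_h$ does not increase supports, and by Peetre's theorem it is
	a differential operator. It is symmetric, so its order $r$ is even unless it vanishes.

	After a rotation, its principal symbol is non-zero at the point $e_n$ and the covector $du_1$. Let
	$f$ be supported near $e_n$ and put $f_\lambda(u)=f(\lambda u_1,u_2,\ldots,u_n)$ for $\lambda\geq1$.
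	In the chart $u=(y,1)$, substituting for $\lambda y_1$ and integrating by parts shows
	\[
		\Lambda_{f_\lambda}^2\varphi(h)=\lambda^{r-1}
		\Bigl(\int c(0,y_2,\ldots,y_m)\,(\partial_1^{r/2}f)^2\,dy+o(1)\Bigr),\qquad\lambda\to\infty,
	\]
	where $c$ is smooth and $c(0)\neq0$. The integral is non-zero for suitable $f$. By \eqref{eq:normg}
	and \eqref{eq:bound}, the left hand side is $O(\lambda^2)$. Therefore $r\leq3$, and so $r\leq2$.

	If $h_0,h_1\in\Kp$ have the same $2$-jet at $u$, then integration along the segment between them
	now gives $E_\varphi[h_0](u)=E_\varphi[h_1](u)$. Thus $e$ exists, and it is smooth by
	\eqref{eq:ellipsoid}.

	Third, we determine the dependence on $Q$. Write $e_{11,11}$ for the second derivative of $e$ with
	respect to $\partial_1^2h$ in the chart. Differentiating $\int E_\varphi[h+tf_\lambda]\,du$ twice in $t$
	gives
	\[
		\Lambda_{f_\lambda}^2\Lambda_1\varphi(h)=\lambda^3
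		\Bigl(\int(c_1e_{11,11})(0,y_2,\ldots,y_m)\,(\partial_1^2f)^2\,dy+o(1)\Bigr)
	\]
	with a positive weight $c_1$, where $e_{11,11}$ is evaluated on the $2$-jet of $h$. This is again
	$O(\lambda^2)$, so $e_{11,11}=0$ at $e_n$. Since $h$ and the orthonormal basis were arbitrary,
	$Q\mapsto e(x,u,Q)$ is affine in all directions of rank one.

	These directions span the symmetric matrices. So the functions with this property are polynomials
	of bounded degree, and they form a $\GL[m]$-module. The highest weight vectors among polynomials on
	symmetric matrices are the products of leading principal minors (see \cite[Section 5.7]{GoWa}). A
	product of $l$ such minors has degree $l$ in $Q_{11}$, so only $l\leq1$ is possible. Hence the module
	is spanned by $1$ and minors.
\end{proof}

\subsubsection{The closed current}

We can now embed valuations, modulo constants, in $\cZ$.

\begin{theorem}\label{th:Psi}
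	There is a continuous $G$-equivariant linear map $\Psi\colon\cV\to\cZ$ whose kernel consists of the
	constants, such that
	\begin{equation}\label{eq:Psi}
		\Lambda_f\varphi(K)=\int_{N(K)}f(\xi)\,\Psi\varphi
	\end{equation}
	for all $\varphi\in\cV^\infty$, $K\in\Kp$ and $f\in C^\infty(S^{n-1})$.
\end{theorem}
\begin{proof}
	Let $\varphi\in\cV^\infty$. The minors of $Q$, multiplied by the volume form of the sphere, are
	restrictions of horizontal $m$-forms to the graph of $Q$, and multiples of $d\alpha$ vanish there. So
	by Lemma~\ref{le:minors} there is a unique smooth primitive form $\psi=\Psi\varphi$ with
	\eqref{eq:Psi}. Uniqueness implies equivariance.

	Next, we show that $\Pi=\alpha\wedge\psi$ is closed. We have
	$d\Pi=-\alpha\wedge d\psi=\alpha\wedge d\alpha\wedge\beta$ for a horizontal $(m-1)$-form $\beta$. From
	$dd\Pi=0$ it follows that $\beta$ is primitive. For $h_{s,t}=h+sf_1+tf_2$, let $\Phi(s,t,\cdot)$ be the
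	parametrization of the normal cycle by the sphere. Then $\Phi^*\alpha=a_1\,ds+a_2\,dt$ with
	$a_i=f_i/h_{s,t}$. By \eqref{eq:Psi}, the integral of $\Phi^*\Pi$ over the sphere is the differential of
	$\varphi(h_{s,t})$. Hence the integral of $\Phi^*d\Pi$ over the sphere vanishes, which means
	\[
		\int_{N(K)}(a_1\,da_2-a_2\,da_1)\wedge\beta=0
	\]
	for all $K\in\Kp$ and all smooth $a_1,a_2$. With $a_2=a_1a$ the integrand is $a_1^2\,da\wedge\beta$. So
	$\beta$ vanishes on all these normal cycles. Being primitive, it is zero.

	We now extend $\Psi$. Fix $K\in\Kp$. The map $(y,u)\mapsto(\nabla h_K(u)+y,u)$ identifies
	$U\times S^{n-1}$ with a neighborhood of $N(K)$. Up to a positive smooth factor,
	$E_\varphi[K+y](u)$ is the value of $\psi$ on the tangent space of $N(K+y)$. By \eqref{eq:weak} and the
	kernel theorem, this function is bounded as a distribution of fixed order by
	$C\sup_{\mathcal C}|\varphi|$. Near any given point of $X$, the functions obtained from finitely many
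	ellipsoids \eqref{eq:ellipsoid} are the coordinates of $\psi$ in a smooth frame of $\cE$. So $\Psi$ is
	continuous for the topology of $\cV$, and it extends to a continuous equivariant map $\cV\to\cZ$.

	It remains to find the kernel. Each operation $K\mapsto g^{-1}K+y+\epsilon B^n$ in
	\eqref{eq:mollify} is induced on normal cycles by an open contact embedding $X\to X$. The right hand
	side of \eqref{eq:Psi} is the integral of the contraction of $\Pi$ with the velocity field of the
	normal cycles. So for $\varphi\in\cV^\infty$, the form $\alpha\wedge\Psi S_\epsilon\varphi$ is the average
	of the pull-backs of $\alpha\wedge\Psi\varphi$ under these embeddings. By continuity, this holds for all
	$\varphi\in\cV$. If $\Psi\varphi=0$, then \eqref{eq:Psi} shows that $S_\epsilon\varphi$ is constant on
	$\Kp$, and hence on $\Ko$. Letting $\epsilon\to0$, we see that $\varphi$ is constant.
\end{proof}

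\subsection{The uniqueness theorems}

\subsubsection{Some annihilators}

By Harish-Chandra's isomorphism, there is a polynomial $z(c)$ in $c\in\C$, with coefficients in the
center of the enveloping algebra $\mathcal U(\mathfrak h)$, which acts on the irreducible module of
highest weight $\nu$ by the scalar
\[
	\prod_{a=1}^m(\nu_a-a+1+c).
\]
For the module $\tau_i$, denote this scalar by $q_i(c)$. The zeros of $q_i$ are simple, and they form the set
\begin{equation}\label{eq:zeros}
	\{-1,0,\ldots,m\}\setminus\{i-1,i\}.
\end{equation}
The next lemma is the key to all three uniqueness results.

\begin{lemma}\label{le:ann}
	The space $\cA_j$ is annihilated by $z(c)$ for all integers $c$ with $j+1\leq c\leq m-1$. If
	$j\geq3$, then it is annihilated by $z(0)$.
\end{lemma}
\begin{proof}
	By convolution over $G$, it suffices to consider smooth $\psi\in\cA_j$. Let $F\colon G\to\tau_j$ be
	the corresponding function. Write $V$ for the standard $H$-module, so that
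	$(\mathfrak p'')^*\cong V$ and $(\mathfrak p')^*\cong V^*$. The left invariant derivatives
	$Y'_1\cdots Y'_sY''_1\cdots Y''_rF(\Id)$ with $Y'_a\in\mathfrak p'$ and $Y''_a\in\mathfrak p''$ define an
	$H$-equivariant map
	\[
		\psi\mapsto J_{s,r}\psi\in\mathrm{Sym}^sV^*\otimes\mathrm{Sym}^rV\otimes\tau_j .
	\]
	We determine which highest weights can occur in its image.

	If $j=0$, then $d''\psi=0$ says that $F$ is constant along $\mathfrak p''$, so $J_{s,r}\psi=0$ for
	$r>0$. If $0<j<m$, then $V\otimes\tau_j$ has two components, of highest weights $\lambda^j+e_1$ and
	$\lambda^j+e_{j+1}$. Alternation vanishes on the first and not on the second, as one sees by
	multiplying the highest weight vector of $\tau_j$ with $d\xi_1$ and $d\xi_{j+1}$. If $j=m$, only the
	first component is present. So for $j>0$, the derivative of $F$ along $\mathfrak p''$ lies everywhere in
	the component of highest weight $\lambda^j+e_1$.

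	It follows, by an argument of Kostant, that the $r$-th derivative lies in the component of
	$V^{\otimes r}\otimes\tau_j$ of highest weight $\lambda^j+re_1$. Indeed, with respect to any two tensor
	factors it lies in the top component. The Casimir operator is a sum of terms involving at most two
	factors, so it acts on this derivative as it does on the top component of the whole product. On all
	other components its eigenvalue is strictly smaller.

	By Pieri's rule, every highest weight $\nu$ in the image of $J_{s,r}$ therefore satisfies
	$\lambda_a\geq\nu_a\geq\lambda_{a+1}$ for $a<m$, where $\lambda=\lambda^j+re_1$, and $r=0$ if $j=0$.
	Thus $\nu_c=-1$ for $j+1\leq c\leq m-1$, and $\nu_2=1$ if $j\geq3$. Each element $z$ in the statement
	consequently satisfies $J_{s,r}z\psi=0$ for all $r,s$. The same is true for all derivatives of $\psi$
	along the center $\R\Id$. By the Poincar\'e--Birkhoff--Witt theorem, $z\psi$ vanishes to infinite order
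	at $o$.

	The elements of $\mathcal U(\mathfrak g)$ which have this property for all smooth $\psi\in\cA_j$ form a
	two-sided ideal. Such an ideal is stable under conjugation by $\SL$. Since $\SL$ is transitive on
	$X$, we conclude that $z\psi$ vanishes everywhere.
\end{proof}

\begin{lemma}\label{le:alternative}
	Let $0\leq j<i\leq m$. There is a central element $z$ of $\mathcal U(\mathfrak h)$ with at least one
	of the following properties.
	\begin{itemize}
		\item It annihilates $\cA_j$ and acts on $\tau_i$ by a non-zero scalar.
		\item It annihilates $\cB_i$ and acts on $\tau_j$ by a non-zero scalar.
	\end{itemize}
\end{lemma}
\begin{proof}
	If $(j,i)\neq(m-1,m)$, then $c=\min\{i,m-1\}$ satisfies $j+1\leq c\leq m-1$ and $c\in\{i-1,i\}$. By
	Lemma~\ref{le:ann} and \eqref{eq:zeros}, $z(c)$ has the first property. The involution
	$(x,\xi)\mapsto(\xi,x)$ intertwines $g$ with $g^{-t}$, and it interchanges $\cE_l$ with $\cE_{m-l}$ and
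	$d'$ with $d''$. So the second property can be achieved if $(j,i)\neq(0,1)$. The two exceptional
	pairs are different because $m\geq2$.
\end{proof}

\subsubsection{The main results}

\begin{proof}[Proof of Theorem \ref{th:main}]
	Let $W$ be the dual of $\pi$. None of the $\tau_j$ is trivial, so $\cZ$ contains no non-zero
	$G$-invariant element. By Theorem~\ref{th:Psi}, invariant valuations are constant. This settles the
	trivial representation. For every other $\pi$, the map $\Psi$ embeds $\Hom_G(\pi,\cV)$ in
	$\Hom_G(\pi,\cZ)$. Assume that the latter has dimension at least two.

	Write $A_l$ for the $\cE_l$-component of an element $A$. Choose $A\neq0$ such that the largest index
	$j$ with $A_j\neq0$ is as small as possible. By Theorem~\ref{th:AG}, the $j$-th components of all
	elements are proportional. So there is an $A'\neq0$ with $A'_j=0$. By \eqref{eq:chain}, the sum
	$\sum_{l<j}A'_l$ has values in $\cZ$, and by the choice of $j$ it is zero. Hence the smallest index $i$
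	with $A'_i\neq0$ is larger than $j$.

	By \eqref{eq:chain} and irreducibility, $A_j$ embeds $\pi$ in $\cA_j$ and $A'_i$ embeds $\pi$ in
	$\cB_i$. So in either case the element $z$ of Lemma~\ref{le:alternative} annihilates $\pi$. On the
	other hand, evaluation at $o$ shows that both $\tau_j$ and $\tau_i$ are quotients of $\pi$ as
	$H$-modules, and $z$ acts non-trivially on one of them. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:SL}]
	First, let $\pi$ be one-dimensional. The only $\tau_j$ containing non-zero $\SL[m]$-fixed vectors are
	the one-dimensional modules $\tau_0$ and $\tau_m$. By Theorem~\ref{th:Psi}, our space is spanned by the
	constants, the volume of $K$ and the volume of $K^*$, and all assertions hold.

	Otherwise, $\pi$ has no non-zero $\SL$-invariant functional. So our space embeds in
	$S=\Hom_{\SL}(\pi,\cZ)$. The point $(e_n,e_1+e_n)$ of the open $B$-orbit is fixed by all scalings of
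	the second coordinate. Hence the Borel subgroup of $\operatorname{SL}(n,\C)$ has an open orbit on the
	complexification of $X$. The restriction of $\pi$ to $\SL$ has length at most two, so
	Theorem~\ref{th:KO} bounds $\dim S$ in terms of $n$.

	Now let $n\geq5$ and $S\neq0$. The group $G/\SL=\R^\times$ acts on $S$ and on
	$\Hom_{\SL}(\pi,\cV)$ by $A\mapsto gAg^{-1}$. The joint eigenvectors in the latter space are the
	valuations \eqref{eq:weight}. Let $\Gamma$ be the generator of the action on $S$, so that
	$YA-AY=\tr(Y)\,\Gamma A$ for $Y\in\mathfrak g$. Twisting by the trace shifts all entries of a highest
	weight equally. Therefore,
	\begin{equation}\label{eq:shift}
		A\,z(c)=z(c-\Gamma)A .
	\end{equation}
	Let $\Theta$ be the set of $c\in\C$ for which $z(c)$ annihilates $\pi$.

	Let $t$ be an eigenvalue of $\Gamma$. The last non-zero component of a corresponding joint eigenvector
	maps $\pi$ injectively to some $\cA_j$. Since $m\geq4$, we have $j\leq m-2$ or $j\geq3$. By
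	Lemma~\ref{le:ann} and \eqref{eq:shift},
	\begin{equation}\label{eq:Theta}
		t+m-1\in\Theta\qquad\text{or}\qquad t\in\Theta .
	\end{equation}
	In particular, $\Theta$ is not empty. For $c\in\Theta$, evaluating \eqref{eq:shift} at $o$ shows that
	$q_i(c-\Gamma)$ annihilates the $i$-th component of every $A\in S$. The zeros \eqref{eq:zeros} are
	simple, so $\Gamma$ is diagonalizable. Moreover, $\Theta\subseteq t+\{-1,\ldots,m\}$ for each
	eigenvalue $t$.

	If $c_-$ and $c_+$ are the elements of $\Theta$ with smallest and largest real part, then
	\eqref{eq:Theta} leaves only the possibilities
	\[
		t\in\{c_-,\ c_-+1,\ c_+-m,\ c_+-m+1\}.
	\]
	So there are at most eight pairs $(s,\varepsilon)$ in \eqref{eq:weight}. By Theorem~\ref{th:main},
	applied to the twists of $W$ by characters, each contributes at most one dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dual}]
	Set $\tilde b(K,L)=b(K,L^*)-b(L,K^*)$. This is a continuous antisymmetric bivaluation with
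	$\tilde b(gK,g^{-t}L)=\tilde b(K,L)$. We have to show that it vanishes.

	For each test section $\eta$, the continuous functional
	$\varphi\mapsto\langle\Psi\varphi,\eta\rangle$ is given by a compactly supported measure on $\Ko$. By
	Fubini's theorem and the kernel theorem, we can therefore apply $\Psi$ in both arguments of $\tilde b$.
	The result is a generalized section over $X\times X$ which satisfies \eqref{eq:chain} in each
	variable. View its components as generalized functions $F_{ji}$ on $G\times G$ with values in
	$\tau_j\otimes\tau_i$. By invariance, $F_{ji}(g_1,g_2)=f_{ji}(g_1^tg_2)$, where
	\begin{equation}\label{eq:bi}
		f_{ji}(h_1^tgh_2)=(h_1^{-1}\otimes h_2^{-1})f_{ji}(g),\qquad h_1,h_2\in H .
	\end{equation}
	We use real orthonormal bases of the $\tau_i$, so that $\tau_i(h^t)=\tau_i(h)^t$.

	First, regard $f_{ii}$ as a square matrix. By \eqref{eq:bi}, its trace is invariant under conjugation
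	by $H$. By Theorem~\ref{th:AG}, the trace is then invariant under transposition. But antisymmetry
	gives $f_{ii}(g^t)=-f_{ii}(g)^t$, so the trace is zero. Translating by $h\in H$ yields
	$\tr(f_{ii}\,\tau_i(h)^{-t})=0$. The matrices $\tau_i(h)$ span all matrices because $\tau_i$ is
	irreducible. Thus $f_{ii}=0$.

	Next, assume that some $F_{ji}$ is non-zero, and choose one with $|i-j|$ minimal. By antisymmetry, we
	can take $j<i$. Then $F_{j+1,i}=0$ and $F_{j,i-1}=0$. By \eqref{eq:chain}, $F_{ji}$ is annihilated by
	$d''$ in the first variable and by $d'$ in the second. By \eqref{eq:bi}, contracting
	$g\mapsto f_{ji}(g^t)$ with vectors of $\tau_i$ now gives a non-zero $H$-equivariant map
	$\tau_i\to\cA_j$. In the same way, $g\mapsto f_{ji}(g)$ gives a non-zero $H$-equivariant map
	$\tau_j\to\cB_i$. This contradicts Lemma~\ref{le:alternative}.

	So all $F_{ji}$ vanish. Applying Theorem~\ref{th:Psi} in one argument and then in the other, we find
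	that $\tilde b(K,L)-\tilde b(B^n,L)$ is independent of $L$. By antisymmetry,
	$\tilde b(K,L)=\varphi(K)-\varphi(L)$ for some $\varphi\in\cV$. Invariance shows that
	$g\varphi-\varphi$ is constant for each $g$. Hence $\Psi\varphi$ is $G$-invariant and therefore zero. So
	$\varphi$ is constant and $\tilde b=0$.
\end{proof}

\subsection{The principal series}\label{sec:principal}

On the open orbit $O_{1n}=\{\xi_1x_n\neq0\}$ we use the coordinates
\[
	y_0=\frac{x_1}{x_n},\quad y_1=\frac1{\xi_1},\quad y_2=-\frac1{x_n},\quad
	\bar x_a=\frac{x_a}{x_n},\quad\bar\xi_a=\frac{\xi_a}{\xi_1},\qquad 1<a<n .
\]
From $x\cdot\xi=1$ we obtain
\[
	\bar\alpha:=\frac{\alpha}{\xi_1x_n}=dy_0+y_1\,dy_2+\sum_a\bar\xi_a\,d\bar x_a .
\]
Thus $d\bar\alpha=dy_1\wedge dy_2+\Omega$ with $\Omega=\sum_ad\bar\xi_a\wedge d\bar x_a$. For
$1\leq k\leq n-1$ put
\[
	\beta_k=d\bar\xi_2\wedge\cdots\wedge d\bar\xi_k\wedge d\bar x_{k+1}\wedge\cdots\wedge d\bar x_{n-1}.
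\]
These are the highest weight vectors, for the middle block $\GL[n-2]$, among the $(m-1)$-forms in
$d\bar\xi,d\bar x$ which are primitive with respect to $\Omega$.

\begin{lemma}\label{le:exist}
	Let $\sigma,\sigma'$ have exponents $p,q\notin\Z$ and let $\theta$ be given by \eqref{eq:theta}. There is
	a non-zero continuous $G$-covariant valuation $M_k^{\sigma,\sigma'}\colon\Ko\to I(\theta)$, which is
	given by \eqref{eq:Mk} if $K\in\Kp$ and $p,q$ have positive real parts.
\end{lemma}
\begin{proof}
	Put $w=(\xi_1,\ldots,\xi_k,x_{k+1},\ldots,x_n)$. The characters $\sigma,\sigma'$ extend uniquely to
	homogeneous distributions on $\R$, and $(\xi_1,x_n)\colon X\to\R^2$ is a submersion. So
	\[
		\omega=\frac{\sigma(w_1)\sigma'(w_n)}{q+n-k}\sum_{a>k}(-1)^{a-1}w_a\,
		dw_1\wedge\cdots\wedge\widehat{dw_a}\wedge\cdots\wedge dw_n
	\]
	is a generalized $m$-form on $X$. By Euler's relation,
	$d\omega=\sigma(w_1)\sigma'(w_n)\,dw_1\wedge\cdots\wedge dw_n$. The group $B$ acts linearly on the first $k$
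	and on the last $n-k$ entries of $w$, and it rescales $w_1$ and $w_n$. This gives
	$b\omega=\theta(b)\omega$ for $b\in B$. For $f\in C_c^\infty(G)$, the form
	$\omega_f=\int f(g)\,g\omega\,dg$ is smooth by transitivity. Therefore,
	\[
		\langle M_k^{\sigma,\sigma'}(K),f\rangle=\int_{N(K)}\omega_f
	\]
	defines a continuous covariant valuation with values in $I(\theta)$.

	For $K\in\Kp$, the function $h_{K^*}^2$ has a positive definite Hessian away from the origin. So the
	map defining $K^{[k]}$ is a homogeneous orientation preserving diffeomorphism of
	$\R^n\setminus\{0\}$, and $w$ maps $N(K)$ onto $\partial K^{[k]}$. If $p,q$ have positive real parts, then
	$\omega$ and $d\omega$ are continuous, and Stokes' theorem gives \eqref{eq:Mk}.

	It remains to prove that the valuation is non-zero. Let $\mathsf D\omega$ be Rumin's differential
	\cite{Rum}, the unique form $d(\omega+\alpha\wedge\gamma)$ which is a multiple of $\alpha$. The valuation
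	$\varphi=\int_{N(\cdot)}\omega_f$ lies in $\cV^\infty$. Since $\alpha$ vanishes on normal cycles, Stokes'
	theorem and \eqref{eq:Psi} give $\alpha\wedge\Psi\varphi=\mathsf D\omega_f$. As $\mathsf D$ is an
	equivariant differential operator, it suffices to show $\mathsf D\omega\neq0$. On $O_{1n}$ we have
	\[
		d\omega=F\,dy_1\wedge dy_2\wedge\beta_k=F\,d\bar\alpha\wedge\beta_k,\qquad
		F=\pm\sigma(\xi_1)\xi_1^{k+1}\sigma'(x_n)x_n^{n-k+1}.
	\]
	Hence $\mathsf D\omega=d\omega-d(F\bar\alpha\wedge\beta_k)=\bar\alpha\wedge dF\wedge\beta_k\neq0$.
\end{proof}

\begin{lemma}\label{le:eigen}
	Let $s_1,s_n\notin\Z$. The space of $\zeta\in\cZ$ with $b\zeta=\theta(b)\zeta$ for all $b\in B$ has
	dimension at most one. It is zero unless $\theta$ has the form \eqref{eq:theta}.
\end{lemma}
\begin{proof}
	We start with Bruhat's argument. Let $\zeta\neq0$ and let $O_{ij}$ be an orbit which is open in the
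	support of $\zeta$. Along this orbit, $\zeta$ has a finite transversal order $r$. Its leading coefficient
	is a non-zero $B$-eigensection, with character $\theta$, of the tensor product of $\cE$, the $r$-th
	symmetric power of the normal bundle and the absolute value of its top exterior power. As $B$ is
	transitive on the orbit, this section is smooth and nowhere zero.

	If $i>1$, then the positive scalings of the first coordinate fix the base point of $O_{ij}$ and act on
	the fiber with integer weights. This contradicts $s_1\notin\Z$. Similarly, $j<n$ contradicts
	$s_n\notin\Z$. So every element of our space is determined by its restriction to $O_{1n}$. There it is
	smooth, and it is determined by its value at $(e_n,e_1+e_n)$.

	On $O_{1n}$, primitivity allows us to write
	\[
		\alpha\wedge\zeta=\bar\alpha\wedge\bigl(dy_1\wedge\gamma_1+dy_2\wedge\gamma_2
		+(dy_1\wedge dy_2-\Omega)\wedge\gamma_0\bigr),
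	\]
	where $\gamma_1,\gamma_2$ and $\gamma_0$ are primitive forms in $d\bar\xi,d\bar x$ of degrees $m-1$ and
	$m-2$, respectively. Consider the unipotent elements of $B$ whose middle block is the identity. They
	preserve $\bar\alpha$, $y_1$, $y_2$, $d\bar\xi$ and $d\bar x$, and they are transitive on the level sets of
	$(y_1,y_2)$. So the coefficients of the $\gamma_l$ depend only on $y_1,y_2$. The scalings of the first
	and last coordinate show that, locally, each coefficient is a multiple of $|y_1|^{a_1}|y_2|^{a_2}$ with
	$a_1,a_2\notin\Z$. The condition $d(\alpha\wedge\zeta)=0$ reads
	\[
		\Omega\wedge d\gamma_0=0\qquad\text{and}\qquad\partial_{y_1}\gamma_2=\partial_{y_2}\gamma_1 .
	\]
	The first equation forces $\gamma_0$ to be locally constant, and hence zero.

	The forms $\gamma_1,\gamma_2$ are eigenvectors for the upper triangular matrices in the middle block, with
	the same character. The $\beta_k$ have distinct weights, so both forms are multiples of a single
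	$\beta_k$. Moreover, $\theta_a(t)=|t|$ for $1<a\leq k$ and $\theta_a(t)=|t|^{-1}$ for $k<a<n$. This is
	\eqref{eq:theta}. Near the base point we now have
	\[
		\alpha\wedge\zeta=|y_1|^{a_1}|y_2|^{a_2}\,\bar\alpha\wedge
		\Bigl(c_1\frac{dy_1}{y_1}+c_2\frac{dy_2}{y_2}\Bigr)\wedge\beta_k ,
	\]
	where the non-integers $a_1,a_2$ depend only on $\theta$. The second equation says $a_1c_2=a_2c_1$,
	which leaves one dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:class}]
	Let $\mu\colon\Ko\to I(\theta)$ be a continuous covariant valuation. The map
	$f\mapsto\Psi\langle\mu(\cdot),f\rangle$ from $C_c^\infty(G)$ to $\cZ$ is continuous and equivariant. Its
	kernel in the sense of Schwartz is invariant, so the map has the form
	$f\mapsto\int f(g)\,g\zeta\,dg$ for a unique $\zeta\in\cZ$. Since $\mu$ has values in $I(\theta)$, we get
	$b\zeta=\theta(b)\zeta$ for $b\in B$.

	If $\zeta=0$, then $\mu$ is constant by Theorem~\ref{th:Psi}. Its value is then an invariant element of
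	$I(\theta)$, which is zero because $\theta$ is not trivial. So $\mu\mapsto\zeta$ is injective, and
	Lemmas~\ref{le:exist} and \ref{le:eigen} complete the proof.
\end{proof}

\end{document}
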